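\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\quad}
\newcommand{\pf}{\smallskip\noindent{\it Proof}\quad}
\newcommand{\fin}{\hfill$\Box$\medskip}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title{\bf Stochastic Burgers-type equations with a distributional flux: strong solutions and the sharp exponent $-2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how irregular the flux $g$ may be in the equation $dX=(\partial_\xi^2X+\partial_\xi g(X))dt+dW$ on the circle, driven by space-time white noise. Earlier uniqueness results require $g$ to be at least H\"older continuous. We prove strong existence, pathwise uniqueness and stability for every distribution $g$ in the Besov space $\cC^\gamma$ with $\gamma>-2/3$. No renormalization is needed. The exponent is sharp: there are smooth fluxes, bounded in $\cC^{-2/3}$ and tending to zero in every $\cC^\gamma$ with $\gamma<-2/3$, whose solutions converge to the solution of an equation with a non-constant flux. As an application, equations with both a Burgers part and a reaction part have a pathwise unique strong solution when the two coefficients are merely Borel functions satisfying growth conditions. For bounded Borel coefficients the associated Fokker-Planck equation has a unique solution as well.
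\end{abstract}

\noindent{\footnotesize{\bf 2020 Mathematics Subject Classification}: 60H15, 60H50, 35R60}

\noindent{\footnotesize{\bf Keywords}: stochastic Burgers equation, regularization by noise, distributional flux, pathwise uniqueness, Fokker-Planck equations}

\section{Introduction}

Let $\T=\R/\mathbb Z$ and $H=L^2(\T)$. We write $|\cdot|_p$ for the norm of $L^p(\T)$ and $\partial$ for the derivative in $\xi\in\T$. For $\gamma<0$, $\cC^\gamma$ denotes the Besov space $B^\gamma_{\infty,\infty}(\R)$.

We study the stochastic semilinear partial differential equation
\begin{equation}\label{full}
dX_t=\big(\partial^2X_t+f(X_t)+\partial g(X_t)\big)dt+dW_t,\qquad X_0=x,\quad t\in[0,T].
\end{equation}
The noise $W$ is a cylindrical Wiener process on $H$, given on a stochastic basis $(\Omega,\cF,\{\cF_t\},P)$. We call $f$ the reaction part and $g$ the flux, or Burgers part.

The basic question is for which drifts such an equation has a unique weak or strong solution. R\"ockner, Zhu and Zhu [RZZ14] construct martingale solutions for drifts with values in $V^*=H^{-1}$ which can be suitably approximated by continuous ones. For equations of type \eqref{full} they obtain pathwise uniqueness if $g$ is locally Lipschitz and $f$ is continuous and one-sided locally Lipschitz. The flux is locally Lipschitz also in the earlier papers [DDT94], [G98].

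It is known that the noise makes such assumptions on the reaction part unnecessary. For $g=0$, strong well-posedness holds for bounded measurable $f$ [GP93] and for $f\in\cC^\alpha$, $\alpha>-1$ [ABLM24], and uniqueness in law for $\alpha>-3/2$ was proved in [BM24]. For abstract $H$-valued drifts see [DFPR13], [ABGS25]. Much less is known about the flux. The term $\partial g(X)$ does not take values in $H$, so Girsanov's theorem does not apply, and $V^*$ is the critical space for the method of Kolmogorov equations. Priola [P21], [P22] proved uniqueness in law for locally H\"older continuous $V^*$-valued drifts; see also [BOS23]. Pathwise uniqueness for classes of H\"older continuous drifts in differential form was recently obtained in [ABOS25]. We know of no uniqueness result for \eqref{full} with a discontinuous flux.

This paper finds the exact threshold for $g$ in the scale $\cC^\gamma$. We prove the following.

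\textbf{(a)} If $f=0$ and $g\in\cC^\gamma$ with $\gamma>-2/3$, then \eqref{full} has a pathwise unique strong solution. It is the limit of the solutions with smooth fluxes $g_n$ whenever $g_n\to g$ in some $\cC^{\gamma'}$, $\gamma'>-2/3$, with a polynomial rate (Theorem 2.7). Examples are all bounded Borel functions, $g(z)=|z|^{-\theta}$ with $0<\theta<2/3$, and almost every realization of a periodic white noise in $z$.

\textbf{(b)} The exponent $-2/3$ cannot be lowered. There are smooth $g_N$, bounded in $\cC^{-2/3}$ and tending to $0$ in $\cC^\gamma$ for all $\gamma<-2/3$, whose solutions converge to the solution with flux $c\cos z$, where $c\ne0$ (Theorem 3.2). So below $-2/3$ the solution map has no continuous extension, even in law.

\textbf{(c)} If $f$ and $g$ are Borel functions satisfying growth conditions, then \eqref{full} has a strong solution which is pathwise unique among all continuous mild solutions (Theorem 4.2). The growth conditions allow a quadratic flux and a dissipative reaction part of arbitrary growth. For bounded Borel $f,g$ we also get uniqueness for the Fokker-Planck equation (Corollary 4.3); compare [BDRS13] for the classical Burgers nonlinearity.

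The exponent has the following heuristic explanation. Let $g$ oscillate with frequencies of order $N$ and amplitude $N^{-\gamma}$. The solution varies by $1/N$ on cells of length $N^{-2}$ and duration $N^{-4}$. On such a cell the flux is a perturbation of relative size $N^{-1-\gamma}$. The term of order $k\ge2$ in the perturbation expansion can therefore leave behind a non-oscillating flux of size $N^{1-k(1+\gamma)}$. For $k=2$ this suggests the threshold $-1/2$, which is the analogue of the exponent $-3/2$ in [ABLM24], [BM24]. But this term cancels, because the derivative of the heat kernel is odd. The term with $k=3$ does not cancel, and it gives $-2/3$.

Our proof of (a) has two steps. First we use this cancellation to expand the primitive in $\xi$ of the drift term over a time step $h$, with an error of order $h^{1+\delta}$. Then we use that the primitive solves a viscous Hamilton-Jacobi equation. Its flow is a contraction in the supremum norm, however large $g'$ is. Hence the local errors can simply be added, and no estimate for the linearized equation is needed.

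Several ingredients are borrowed. The dyadic martingale argument is L\^e's stochastic sewing [L20]. Deriving uniqueness from a local error estimate and a stable flow is an idea of Davie [Da07], [Da08] and Shaposhnikov [S16]. Our notion of solution combines that of [BC01], [ABLM24] with a controlledness condition in the spirit of [Gu04]. The number $-2/3$ also bounds the range of second order expansions for finite dimensional equations with distributional drift [DD16], [CC18], where the drift has to be supplemented by additional data. Measurable reaction parts are treated by the monotone approximation of [GP93].

Unlike [RZZ14], we use periodic boundary conditions and coefficients which do not depend on $(\xi,t)$. Results (a), (b) and (c) are proved in Sections 2, 3 and 4, respectively.

\section{Existence and uniqueness of strong solutions}

In this section and the next we consider
\begin{equation}\label{eq}
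dX_t=\big(\partial^2X_t+\partial g(X_t)\big)dt+dW_t,\qquad X_0=x.
\end{equation}
A function on $\R$ is called \emph{smooth} if it is bounded together with all its derivatives. For smooth $g$, Picard iteration gives a unique mild solution of \eqref{eq}.

Let $A=\partial^2$, let $S_t=e^{tA}$, and let $G_t$ be the kernel of $S_t$ on $\T$. Put $E_s=E[\,\cdot\,|\cF_s]$ and
$$W_A(s,t)=\int_s^tS_{t-r}dW_r,\qquad Z_{s,t}Y=S_{t-s}Y+W_A(s,t).$$
The variance of $W_A(s,s+r)(\xi)$ is $\sigma_r=\int_0^rG_{2t}(0)dt$, which is comparable to $\sqrt r$ on $[0,T]$. For a random function $Y$ on $\T$ set
$$\|Y\|_p=(E|Y|_p^p)^{1/p},\qquad [Y]_p=\sup_{\eta\ne0}\frac{\|Y(\cdot+\eta)-Y\|_p}{|\eta|^{1/2}},\qquad J_p(Y)=1+[Y]_p.$$
Constants may depend on $T$ and on $p\in[2,\infty)$. We use the standard bounds $[W_A(s,t)]_p\le C$ and, for $k\ge1$,
\begin{equation}\label{heat}
\begin{gathered}
\|\partial^kS_rY\|_p\le Cr^{-k/2}\min\big(\|Y\|_p,\,r^{1/4}[Y]_p\big),\\
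[\partial S_rY]_p\le Cr^{-3/4}\|Y\|_p,\qquad \|S_rY-Y\|_p\le Cr^{1/4}[Y]_p.
\end{gathered}
\end{equation}

Let $\Gamma_v$ be convolution on $\R$ with the centered Gaussian law of variance $v$. For $\gamma<0$ we use the norm $\|\phi\|_{\cC^\gamma}=\sup_{0<v\le1}v^{-\gamma/2}\sup|\Gamma_v\phi|$. Then, for fixed $c>0$ and $k\ge0$,
\begin{equation}\label{gauss}
\sup|(\Gamma_v\phi)^{(k)}|\le C\|\phi\|_{\cC^\gamma}\,r^{(\gamma-k)/4}\qquad\text{if } v\ge c\sqrt r,\ 0<r\le T.
\end{equation}

\head{Hypothesis 2.1} (i) $g\in\cC^{\gamma_0}$ for some $\gamma_0\in(-2/3,0)$.

(ii) $x$ is an $\cF_0$-measurable random variable in $C(\T)$ with $J_p(x)<\infty$ for all $p$.
\medskip

The smooth functions $g_n:=\Gamma_{1/n}g$ converge to $g$ in $\cC^\gamma$ for every $\gamma<\gamma_0$. Since our estimates will also be used at the critical exponent, we state them in terms of
$$\omega_\phi(h)=\inf_{|\delta|\le1/48}\|\phi\|_{\cC^{-2/3+4\delta}}\,h^\delta,\qquad \bar\omega_\phi(h)=\sum_{j\ge0}\omega_\phi(2^{-j}h),\qquad \Lambda_\phi=\sup_{h\le T}\bar\omega_\phi(h).$$
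In the present section it is enough to know that
\begin{equation}\label{omega}
\omega_\phi(h)\le\bar\omega_\phi(h)\le C_\delta\|\phi\|_{\cC^{-2/3+4\delta}}\,h^\delta,\qquad 0<\delta\le1/48.
\end{equation}

A family $\Psi_{s,t}$, indexed by $s\le t$ in a subinterval of $[0,T]$, is called \emph{additive} if $\Psi_{s,t}$ is $\cF_t$-measurable and $\Psi_{s,t}=S_{t-u}\Psi_{s,u}+\Psi_{u,t}$ for $s\le u\le t$. We write $\cD_n$ for the partition of $[s,t]$ into $2^n$ equal intervals. The first lemma is a form of stochastic sewing.

\head{Lemma 2.2} Let $\theta>1/2$ and let $\Psi$ be additive. Assume that $\|\Psi_{s,t}\|_p=o((t-s)^{1/2})$ uniformly, and that $\|E_s\Psi_{s,t}\|_p\le B(t-s)^\theta$ for all $s\le t$. Then, with $h=t-s$,
$$\|\Psi_{s,t}\|_p+h^{1/2}\|\partial\Psi_{s,t}\|_p\le CBh^\theta.$$
If $\theta>3/4$, then also $[\partial\Psi_{s,t}]_p\le CBh^{\theta-3/4}$.

\pf Put $M_{s,t}=\Psi_{s,t}-E_s\Psi_{s,t}$ and $M^n=\sum_{[s',t']\in\cD_n}S_{t-t'}M_{s',t'}$. For martingale differences $d_i$, Burkholder's inequality at each $\xi$ and Minkowski's inequality give $\|\sum d_i\|_p^2\le C\sum\|d_i\|_p^2$. Hence $M^n\to0$. If $u$ is the midpoint of $[s',t']$, then
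$$M_{s',t'}-S_{t'-u}M_{s',u}-M_{u,t'}=(E_u-E_{s'})\Psi_{u,t'}.$$
These are again martingale differences, so $\|M^n-M^{n+1}\|_p\le CB2^{n/2}(2^{-n}h)^\theta$. Summing over $n$ bounds $\|\Psi_{s,t}\|_p$. With $h_j=2^{-j}h$, additivity gives $\Psi_{s,t}=\sum_{j\ge0}S_{h_{j+1}}\Psi_{t-h_j,t-h_{j+1}}$. The other two bounds now follow from \eqref{heat}. \fin

For smooth $\phi,g$, an $\cF_s$-measurable $Y$ and $y\in C(\T)$ define
\begin{gather*}
I^\phi_{s,t}(Y)=\int_s^tS_{t-r}\phi(Z_{s,r}Y)dr,\qquad a^\phi_h(y)=EI^\phi_{0,h}(y),\\
b^{\phi,g}_h(y)=E\int_0^hS_{h-r}\big[\phi'(Z_{0,r}y)\,\partial I^g_{0,r}(y)\big]dr.
\end{gather*}
Thus $a+b$ is the expansion of $E\int_0^hS_{h-r}\phi(X_r)dr$ to first order in $g$. The deterministic maps $a$ and $b$ will be evaluated at random arguments.

Let $h=t-s$, let $u$ be the midpoint of $[s,t]$, and put $Z=Z_{s,u}Y$. For $r\ge u$ we have $Z_{s,r}Y=Z_{u,r}Z$ and $I^g_{s,r}(Y)=S_{r-u}I^g_{s,u}(Y)+I^g_{u,r}(Z)$. Splitting the time integrals at $u$ gives
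\begin{equation}\label{chen}
\begin{aligned}
a^\phi_h(Y)&=S_{h/2}a^\phi_{h/2}(Y)+E_sa^\phi_{h/2}(Z),\\
b^{\phi,g}_h(Y)&=S_{h/2}b^{\phi,g}_{h/2}(Y)+E_s\big[b^{\phi,g}_{h/2}(Z)+Da^\phi_{h/2}(Z)\,\partial I^g_{s,u}(Y)\big].
\end{aligned}
\end{equation}

\head{Lemma 2.3} Let $\phi,g$ be smooth, $h=t-s$, $\omega=\omega_\phi(h)$ and $M=\|g\|_{\cC^{-2/3}}$.

(i) For $\cF_s$-measurable $Y$,
$$\|I^g_{s,t}(Y)\|_p+h^{1/2}\|\partial I^g_{s,t}(Y)\|_p+h^{3/4}[\partial I^g_{s,t}(Y)]_p\le CMh^{5/6}.$$

(ii) For arbitrary random $Y,Y'$,
\begin{gather*}
\|a^\phi_h(Y)\|_p\le C\omega h^{5/6},\qquad \|a^\phi_h(Y')-a^\phi_h(Y)\|_p\le C\omega h^{7/12}\|Y'-Y\|_p,\\
\|a^\phi_h(Y')-a^\phi_h(Y)-Da^\phi_h(Y)(Y'-Y)\|_p\le C\omega h^{1/3}\|Y'-Y\|_{2p}^2.
\end{gather*}

(iii) If $J_p(Y),J_p(Y')\le J$, $q\in\{p,2p\}$ and $1/q'=1/q+1/(2p)$, then
\begin{gather*}
\|b^{\phi,g}_h(Y)\|_{2p}\le CM\omega J^{1/2}h^{11/12},\\
\|b^{\phi,g}_h(Y')-b^{\phi,g}_h(Y)\|_{q'}\le CM\omega J^{1/2}h^{2/3}\|Y'-Y\|_q.
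\end{gather*}

\pf We have $a^\phi_h(y)=\int_0^hS_{h-r}(\Gamma_{\sigma_r}\phi)(S_ry)dr$, so (ii) follows from \eqref{gauss} and Taylor's formula. The family $(s',t')\mapsto I^g_{s',t'}(Z_{s,s'}Y)$ is additive, with conditional expectation $a^g_{t'-s'}(Z_{s,s'}Y)$. Since $\omega_g\le M$, Lemma 2.2 gives (i).

For (iii), fix $|\delta|\le1/48$ and normalize $\|\phi\|_{\cC^{-2/3+4\delta}}=M=1$. We identify functions on $\T$ with periodic functions and put
\begin{equation}\label{K}
K(\tau,\eta)=1_{\{\tau>0\}}\,\partial_\eta\big[(4\pi\tau)^{-1/2}e^{-\eta^2/(4\tau)}\big],\qquad(\tau,\eta)\in\R^2.
\end{equation}
Then $b^{\phi,g}_h(y)=\int_0^hS_{h-r}\beta_r(y)dr$, where
$$\beta_r(y)(\xi)=\int_0^r\!\int_\R K(\tau,\eta)\,\Phi\big(m(y),d(y)\big)\,d\eta\,d\tau.$$
Here $m(y)=S_ry(\xi)$, $d(y)=S_{r-\tau}y(\xi-\eta)-S_ry(\xi)$, and
$$\Phi(m,d)=E\big[\phi'\big(m+W_A(0,r)(\xi)\big)\,g\big(m+d+W_A(0,r-\tau)(\xi-\eta)\big)\big].$$
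As $J_p$ is convex, it suffices to show that
\begin{equation}\label{beta}
\|\beta_r(Y)\|_{2p}\le CJ^{1/2}r^{\delta-1/12},\qquad \|D\beta_r(Y)U\|_{q'}\le CJ^{1/2}r^{\delta-1/3}\|U\|_q.
\end{equation}

The covariance of the two Gaussian variables in $\Phi$ is $v_0=\int_0^{r-\tau}G_{\tau+2t}(\eta)dt$. Put $v_1=\sigma_r-v_0$, $v_2=\sigma_{r-\tau}-v_0$ and $\tau_*=\tau\wedge(r-\tau)$. Since $G_t(\eta)\le G_t(0)$ and $G_t(0)$ decreases in $t$,
$$v_1\ge\sigma_{\tau/2}\ge c\sqrt\tau,\qquad v_2\ge\int_0^{\tau_*}\big(G_{2t}(0)-G_{3t}(0)\big)dt\ge c\sqrt{\tau_*}.$$
So the pair is, in law, a common Gaussian variable of variance $v_0$ plus two independent ones of variances $v_1,v_2$. This means
\begin{equation}\label{Phi}
\Phi(m,d)=\Gamma_{v_0}\big[(\Gamma_{v_1}\phi')\,(\Gamma_{v_2}g)(\cdot+d)\big](m).
\end{equation}
We shall use $\int|K(\tau,\eta)|(|\eta|+\sqrt\tau)^\alpha d\eta\le C\tau^{(\alpha-1)/2}$ for $0\le\alpha\le2$. Let $\mathcal N=\{\tau\le r/2,\ |\eta|\le\sqrt r\}$.

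Outside $\mathcal N$, the integral of $|K|$ in $\eta$ is at most $C\sqrt\tau/r$. By \eqref{gauss} and \eqref{Phi}, the derivatives of $\Phi$ of order $j\in\{0,1\}$ are bounded by $C\tau^{\delta-5/12}\tau_*^{-1/6-j/4}$. The product of these two bounds has integral $Cr^{\delta-1/12-j/4}$ over $\tau\in(0,r)$. So this region satisfies \eqref{beta}.

On $\mathcal N$ we have $v_0\ge c\sqrt r$. Letting derivatives in $m$ fall on $\Gamma_{v_0}$ we obtain
$$|\partial_m^i\partial_d^j\Phi|\le Cr^{-i/4}\tau^{\delta-7/12-j/4},\qquad i,j\in\{0,1\}.$$
The variances $v_0,v_1,v_2$ are even in $\eta$, while $K$ is odd. Therefore on $\mathcal N$ we may replace $\Phi(m,d)$ by $\Phi_0(m,d)=\Phi(m,d)-\Phi(m,0)$ without changing the integral. This is the cancellation mentioned in the introduction. We have
$$|\partial_m^i\Phi_0|\le Cr^{-i/4}\tau^{\delta-7/12}\big(|d|\tau^{-1/4}\big)^{1/2},$$
and by \eqref{heat}
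$$\|d(Y)\|_p\le C(|\eta|+\sqrt\tau)r^{-1/4}J,\qquad \|d(U)\|_q\le C(|\eta|+\sqrt\tau)r^{-1/2}\|U\|_q.$$
Consequently, for $i=0,1$,
$$\iint_{\mathcal N}|K|\,\|\partial_m^i\Phi_0(m(Y),d(Y))\|_{2p}\le CJ^{1/2}r^{-i/4-1/8}\int_0^r\tau^{\delta-23/24}d\tau\le CJ^{1/2}r^{\delta-1/12-i/4},$$
and
$$\iint_{\mathcal N}|K|\sup|\partial_d\Phi_0|\,\|d(U)\|_q\le Cr^{-1/2}\|U\|_q\int_0^r\tau^{\delta-5/6}d\tau\le Cr^{\delta-1/3}\|U\|_q.$$
The derivative of $\Phi_0(m(y),d(y))$ in direction $U$ is $\partial_m\Phi_0\,m(U)+\partial_d\Phi_0\,d(U)$. H\"older's inequality now gives \eqref{beta}. \fin

The terms $I^\phi$ and $a^\phi$ are linear in $\phi$, and $b^{\phi,g}$ is bilinear. By Lemma 2.3 they extend by continuity to all $\phi,g$ satisfying Hypothesis 2.1 (i), where for $b$ we require $J_p(Y)<\infty$. The lemma remains true for these extensions, and so does \eqref{chen} for smooth $\phi$.

For a continuous adapted process $X$ in $C(\T)$ put
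$$\psi_{s,t}=X_t-Z_{s,t}X_s,\qquad Q_p(X)=\sup_tJ_p(X_t)+\sup_{s<t}\frac{\|\psi_{s,t}-\partial I^g_{s,t}(X_s)\|_p}{(t-s)^{5/12}}.$$
The suprema are taken over the time interval under consideration.

\head{Definition 2.4} A continuous adapted process $X$ in $C(\T)$ with $X_0=x$ is a \emph{solution} of \eqref{eq} if $Q_p(X)<\infty$ for all $p$, and for every $t$
\begin{equation}\label{sol}
X_t=S_tx+W_A(0,t)+\lim_{n\to\infty}\int_0^t\partial S_{t-r}g_n(X_r)dr
\end{equation}
in probability in $H$. It is \emph{strong} if it is adapted to the completed filtration generated by $x$ and $W$.

\head{Remark} If $g$ is a bounded function, then $\partial I^g_{s,t}$ and, for any mild solution, $\psi_{s,t}$ are bounded by $C(t-s)^{1/2}$. The condition on $Q_p$ then holds automatically. By \eqref{size} below, the limit in \eqref{sol} does not depend on the choice of the approximating sequence.

\head{Proposition 2.5} Let $g$ satisfy Hypothesis 2.1 (i). Let $X$ be any continuous adapted process with $Q=Q_p(X)<\infty$ on some interval, and let $\phi$ be smooth. With $h=t-s$ set
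$$\Psi^\phi_{s,t}=\int_s^tS_{t-r}\phi(X_r)dr,\qquad R_{s,t}=E_s\Psi^\phi_{s,t}-a^\phi_h(X_s)-b^{\phi,g}_h(X_s).$$
Then, with $C$ depending only on $p$, $T$ and a bound for $\|g\|_{\cC^{-2/3}}$,
\begin{gather}
\Big\|R_{s,t}-\sum_{[s',t']\in\cD_n}S_{t-t'}E_sR_{s',t'}\Big\|_p\le CQh\sum_{0\le j<n}\omega_\phi(2^{-j}h),\label{partial}\\
\|R_{s,t}\|_p\le CQh\,\bar\omega_\phi(h),\label{rem}\\
\|\Psi^\phi_{s,t}\|_p+h^{1/2}\|\partial\Psi^\phi_{s,t}\|_p+h^{3/4}[\partial\Psi^\phi_{s,t}]_p\le C\Lambda_\phi Qh^{5/6},\label{size}\\
\|\partial\Psi^\phi_{s,t}-\partial I^\phi_{s,t}(X_s)\|_p\le C\Lambda_\phi\big(Q^{1/2}h^{5/12}+Qh^{1/2}\big).\label{contr}
\end{gather}

\pf Let $u$ be the midpoint of $[s,t]$, $Z=Z_{s,u}X_s$ and $Z'=Z+\partial I^g_{s,u}(X_s)$. By Lemma 2.3 (i) and the definition of $Q$,
$$\|Z'-Z\|_{2p}\le Ch^{1/3},\qquad\|X_u-Z'\|_p\le Qh^{5/12},\qquad J_p(Z)+J_p(Z')\le CQ.$$
Write $a=a^\phi_{h/2}$ and $b=b^{\phi,g}_{h/2}$. By \eqref{chen}, $R_{s,t}-S_{h/2}R_{s,u}-E_sR_{u,t}$ is the conditional expectation of
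\begin{multline*}
\big[a(X_u)-a(Z')\big]+\big[a(Z')-a(Z)-Da(Z)(Z'-Z)\big]\\
+\big[b(Z')-b(Z)\big]+\big[b(X_u)-b(Z')\big].
\end{multline*}
By Lemma 2.3, the norms $\|\cdot\|_p$ of the first three brackets are bounded by $C\omega_\phi(h)$ times
$$h^{7/12}\cdot Qh^{5/12},\qquad h^{1/3}\cdot h^{2/3},\qquad Q^{1/2}h^{2/3}\cdot h^{1/3},$$
respectively. For the last bracket we use $\|\cdot\|_p\le\|\cdot\|_{2p}^{1/2}\|\cdot\|_{2p/3}^{1/2}$ and both parts of Lemma 2.3 (iii), with $q=p$. This gives $C\omega_\phi(h)$ times
$$\big(Q^{1/2}h^{11/12}\big)^{1/2}\big(Q^{1/2}h^{2/3}\cdot Qh^{5/12}\big)^{1/2}=Qh.$$
As $Q\ge1$, we have proved \eqref{partial} for $n=1$. The general case follows by applying this to each interval of $\cD_0,\dots,\cD_{n-1}$.

Next, $\|\psi_{s,t}\|_p\le Ch^{1/3}+Qh^{5/12}$. Since $\phi'$ is bounded, both $E_s\Psi^\phi_{s,t}-a^\phi_h(X_s)$ and $b^{\phi,g}_h(X_s)$ have norm $O(h^{4/3})$, directly from their definitions. So the sum on the left of \eqref{partial} tends to zero as $n\to\infty$, and \eqref{rem} follows. Together with Lemma 2.3 it gives $\|E_s\Psi^\phi_{s,t}\|_p\le C\Lambda_\phi Qh^{5/6}$. Lemma 2.2 then yields \eqref{size}.

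Finally, consider the additive family $\Psi^\phi_{s',t'}-I^\phi_{s',t'}(Z_{s,s'}X_s)$ on $[s,t]$. With $h'=t'-s'$, its conditional expectation given $\cF_{s'}$ is
$$a^\phi_{h'}(X_{s'})-a^\phi_{h'}(Z_{s,s'}X_s)+b^{\phi,g}_{h'}(X_{s'})+R_{s',t'}.$$
This has norm at most $C\Lambda_\phi(Q^{1/2}h^{1/3}+Qh^{5/12})(h')^{7/12}$. Lemma 2.2 gives \eqref{contr}. \fin

\head{Proposition 2.6} Let $g$ be smooth with $\|g\|_{\cC^{-2/3}}+\Lambda_g\le M$. Let $X$ be the mild solution on $[t_0,T]$ with an initial value satisfying $J_p(X_{t_0})<\infty$. Then $Q_p(X)\le CJ_p(X_{t_0})$, where $C$ depends only on $p,T,M$.

\pf Let $Q$ be the value of $Q_p(X)$ on $[t_0,t_0+\ell]$. It is finite because $g$ is bounded. Since $\psi_{s,t}=\partial\Psi^g_{s,t}$, \eqref{size} and \eqref{contr} give
$$Q\le J_p(X_{t_0})+C+CQ^{1/2}+C\ell^{1/12}Q.$$
So $Q\le CJ_p(X_{t_0})$ for some $\ell=\ell(p,T,M)>0$. Iteration bounds $J_p(X_t)$ on $[t_0,T]$, and then the second term of $Q_p$ for $t-s\le\ell$. For $t-s>\ell$ we use the additivity of $\psi$ and Lemma 2.3 (i). \fin

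\head{Theorem 2.7} Assume Hypothesis 2.1. Then \eqref{eq} has a strong solution $X$, and any two solutions on the same stochastic basis with the same $x$ and $W$ coincide. Moreover, let $0<\delta\le1/48$ be such that $\gamma:=-2/3+4\delta<\gamma_0$. Let $\tilde g$ be smooth, with $\|g\|_{\cC^\gamma}+\|\tilde g\|_{\cC^\gamma}\le M$, and let $\tilde X$ be the mild solution with flux $\tilde g$ and initial value $x$. Then for every $p$
\begin{equation}\label{stab}
\Big(E\sup_{t\le T}|X_t-\tilde X_t|_\infty^p\Big)^{1/p}\le C\|g-\tilde g\|_{\cC^\gamma}^{\delta/6},
\end{equation}
where $C$ depends only on $p,T,\delta,M$ and the numbers $J_q(x)$.

\pf We first prove \eqref{stab} for an arbitrary solution $X$, with a constant which also depends on $Q_{2p}(X)$. We may assume $p\ge1/\delta$. Put $\Delta=\|g-\tilde g\|_{\cC^\gamma}$.

By \eqref{omega}, \eqref{size} and linearity in $\phi$, $\Psi^{g_n}_{s,t}$ and $\partial\Psi^{g_n}_{s,t}$ converge in $\|\cdot\|_p$. The limit $\Psi_{s,t}$ is additive, and $\partial\Psi_{s,t}=\psi_{s,t}$ by \eqref{sol}. It satisfies $\|\Psi_{s,t}\|_p\le C(t-s)^{5/6}$ and, by \eqref{rem},
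\begin{equation}\label{davie}
\|E_s\Psi_{s,t}-a^g_{t-s}(X_s)-b^{g,g}_{t-s}(X_s)\|_p\le C(t-s)^{1+\delta}.
\end{equation}
Suppose for the moment that $\Delta\le1$, and take $h\in(0,1]$ with $\Delta\le h^{5/12}$. Fix $t\in(0,T]$ and a partition $0=t_0<\dots<t_k=t$ of mesh at most $h$, with $k\le T/h+1$. Let $X^i$ be the mild solution with flux $\tilde g$ started from $X_{t_i}$ at time $t_i$, and put $\Psi^i_{s,r}=\int_s^rS_{r-r'}\tilde g(X^i_{r'})dr'$. By Proposition 2.6, $Q_{2p}(X^i)\le C$, where $Q_{2p}$ is formed with $\tilde g$. Hence \eqref{davie} also holds for $(\Psi^i,X^i,\tilde g)$.

\emph{Step 1: the local error.} For $s\in[t_i,t_{i+1}]$ the bounds on $Q_{2p}$ give
$$\|X_s-X^i_s\|_{2p}\le Ch^{5/12}+\|\partial I^{g-\tilde g}_{t_i,s}(X_{t_i})\|_{2p}\le Ch^{5/12}.$$
Let $[s,s+h']\subset[t_i,t_{i+1}]$. We subtract the two versions of \eqref{davie} and use Lemma 2.3, first to change $g$ into $\tilde g$ and then to change $X_s$ into $X^i_s$. This yields
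\begin{align*}
\|E_s(\Psi-\Psi^i)_{s,s+h'}\|_p&\le C\big[\Delta(h')^{5/6+\delta}+h^{5/12}(h')^{7/12+\delta}+(h')^{1+\delta}\big]\\
&\le Ch^{5/12}(h')^{7/12+\delta}.
\end{align*}
By Lemma 2.2, $w_i=(\Psi-\Psi^i)_{t_i,t_{i+1}}$ satisfies $\|w_i\|_p+h^{1/2}\|\partial w_i\|_p\le Ch^{1+\delta}$. From $|w|_\infty\le|w|_p+C|w|_p^{1-1/p}|\partial w|_p^{1/p}$ we get
\begin{equation}\label{local}
(E|w_i|_\infty^p)^{1/p}\le Ch^{1+\delta-1/(2p)}\le Ch^{1+\delta/2}.
\end{equation}

\emph{Step 2: the maximum principle.} For $r\ge t_i$ put $U^i_r=S_{r-t_i}\Psi_{0,t_i}+\Psi^i_{t_i,r}$. Then $X^i_r=Z_{0,r}x+\partial U^i_r$. So all the $U^i$ solve the same Hamilton-Jacobi equation
$$\partial_rU=\partial^2U+\tilde g(Z_{0,r}x+\partial U).$$
On $[t_{i+1},t]$ the difference $w=U^{i+1}-U^i$ therefore solves $\partial_rw=\partial^2w+B\,\partial w$ with $|B|\le\sup|\tilde g'|$, and its initial value is $w_i$. By the maximum principle, $|U^{i+1}_t-U^i_t|_\infty\le|w_i|_\infty$ almost surely. Note that $\tilde g'$ does not enter this bound. Summing over $i$ and using \eqref{local}, we get $\|U^k_t-U^0_t\|_p\le Ch^{\delta/2}$. Letting $h$ decrease to $\Delta^{12/5}$, we conclude that
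$$\|\Psi_{0,t}-\Psi^0_{0,t}\|_p\le C\Delta^\delta.$$
For $\Delta>1$ this bound follows from \eqref{size}.

\emph{Step 3: interpolation.} The difference $Y_t=X_t-\tilde X_t=\partial(\Psi_{0,t}-\Psi^0_{0,t})$ satisfies $[Y_t]_p\le C$. By \eqref{heat}, $\|Y_t\|_p\le C(\tau^{-1/2}\Delta^\delta+\tau^{1/4})$ for all $\tau>0$, and so $\|Y_t\|_p\le C\Delta^{\delta/3}$. Also $\|Y_t-S_{t-s}Y_s\|_p\le C(t-s)^{1/3}$, whence $\|Y_t-Y_s\|_p\le C(t-s)^{1/4}$. Thus $Y$ is bounded in $L^p(\Omega;W^{1/5,p}((0,T)\times\T))$. By interpolation, its norm in $L^p(\Omega;W^{1/10,p})$ is at most $C\Delta^{\delta/6}$. Since $p>20$, the Sobolev embedding gives \eqref{stab}.

\emph{Step 4: uniqueness and existence.} Let $X^{(n)}$ be the mild solution with flux $g_n$. By \eqref{stab} every solution is the limit of $X^{(n)}$, which proves uniqueness.

By Proposition 2.6, each $X^{(n)}$ is a solution for $g_n$ in the sense of Definition 2.4, and $\sup_nQ_p(X^{(n)})\le CJ_p(x)$ for all $p$. So \eqref{stab} shows that $X^{(n)}-Z_{0,\cdot}x$ converges in $L^p(\Omega;C([0,T]\times\T))$. The resulting limit $X$ of $X^{(n)}$ is adapted to $x$ and $W$. For smooth $\phi$, $\partial I^\phi_{s,t}(Y)$ is continuous in $Y$, and the bound in Lemma 2.3 (i) is uniform in $Y$. Hence $\partial I^{g_n}_{s,t}(X^{(n)}_s)\to\partial I^g_{s,t}(X_s)$, and $Q_p(X)\le CJ_p(x)$. Finally, \eqref{size} applied to $X^{(n)}$ and $\phi=g_n-g_j$ gives
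$$\Big\|X^{(n)}_t-Z_{0,t}x-\int_0^t\partial S_{t-r}g_j(X^{(n)}_r)dr\Big\|_p\le C\|g_n-g_j\|_{\cC^\gamma}.$$
Letting $n\to\infty$ and then $j\to\infty$ proves \eqref{sol}. \fin

\head{Remark 2.8} Let $X,X'$ solve \eqref{eq} with the same smooth flux and the same noise, but with additional bounded forcing terms $F,F'$. Then $w=X-X'$ solves $\partial_tw=\partial^2w+\partial(Bw)+F-F'$ with $B$ bounded. Testing with $\min(w^+/\varepsilon,1)$ and letting $\varepsilon\to0$ gives Kato's inequality
\begin{equation}\label{kato}
|w_t^+|_1\le|w_s^+|_1+\int_s^t\!\int_\T1_{\{w>0\}}(F-F')\,d\xi\,dr.
\end{equation}
In particular, for smooth fluxes the solution map is order preserving and a contraction in $L^1(\T)$. Both properties pass to the limit. By density, the approximations $X^{(n)}$ converge in probability in $C([0,T];L^1(\T))$ for every initial value $x\in H$.

\section{Failure of stability at the exponent $-2/3$}

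We first introduce the constant produced by the terms of third order. Let $K$ be as in \eqref{K}, let $\nu$ be a standard normal variable, and put
$$\rho(t,y)=\frac1{2\pi}\int_\R\frac{1-e^{-k^2|t|}\cos ky}{k^2}\,dk=\frac12E\big|y+\sqrt{2|t|}\,\nu\big|,\qquad(t,y)\in\R^2.$$
The second formula shows that $\rho$ is even in each variable, subadditive and comparable to $|y|+\sqrt{|t|}$. It also shows that $\rho(a^2t,ay)=a\rho(t,y)$ for $a>0$, and that $\partial_y\rho$ has the sign of $y$. Moreover, $|K|\le C\rho^{-2}$.

Fix $\lambda\in(0,1/2)$ and put $(k_1,k_2,k_3)=(1,-1-\lambda,\lambda)$. For $\zeta_1,\zeta_2,\zeta_3\in\R^2$ set
$$\mathcal T=\sum_{\rm trees}\ \prod_{i\to j}k_iK(\zeta_i-\zeta_j),\qquad \mathcal V=-\frac12\sum_{i<j}k_ik_j\,\rho(\zeta_i-\zeta_j).$$
The sum runs over the nine rooted trees on $\{1,2,3\}$. The product runs over the two edges of the tree, directed from parent to child. Define
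$$c_\lambda=\iint\mathcal T\,e^{-\mathcal V},$$
where we integrate over two of the three points and keep the third fixed. By translation invariance it does not matter which point is fixed.

\head{Lemma 3.1} The integral $c_\lambda$ converges absolutely, and $c_\lambda\ne0$ for all sufficiently small $\lambda$.

\pf Take $\zeta_2=0$, $\zeta_1=\zeta=(t,y)$ and $\zeta_3=w$. Put $D=\rho(w-\zeta)-\rho(w)$ and $e_\lambda(w)=e^{-\lambda^2\rho(w)/2}$. Then $|D|\le\rho(\zeta)$ and
$$e^{-\mathcal V}=e^{-(1+\lambda)\rho(\zeta)/2}\,e^{\lambda D/2}\,e_\lambda(w)\le e^{-\rho(\zeta)/2}e_\lambda(w).$$
Since $K$ is locally integrable, the integral converges absolutely.

The three trees without an edge between $1$ and $2$ contain the factor $k_3=\lambda$. The parabolic dimension of $\R^2$ is three, so together they contribute at most
$$C\lambda\iint\rho(w-\zeta)^{-2}\rho(w)^{-2}e^{-\rho(\zeta)/2}dw\,d\zeta\le C\lambda\int\rho(\zeta)^{-1}e^{-\rho(\zeta)/2}d\zeta\le C\lambda.$$

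For the other six trees we integrate in $w$ first. Let $\kappa$ be either $K$ or $\check K=K(-\,\cdot)$, and put $j_\kappa=\int\kappa\,\partial_y\rho\,e^{-\rho/2}$. We claim that, as $\lambda\to0$,
\begin{align}
\lambda\int\kappa(w)\,e^{\lambda D/2}e_\lambda(w)\,dw&\to-\frac y2\,j_\kappa,\label{l1}\\
\int\big(\kappa(w-\zeta)-\kappa(w)\big)e^{\lambda D/2}e_\lambda(w)\,dw&\to-\frac y2\,j_\kappa,\label{l2}
\end{align}
and that both left-hand sides are bounded by $C(1+\rho(\zeta))^2e^{\lambda\rho(\zeta)/2}$.

We have $\int\kappa e_\lambda=0$ by oddness and $\int|\kappa|e_\lambda=C\lambda^{-2}$ by scaling. So the left side of \eqref{l1} equals $\frac{\lambda^2}2\int\kappa De_\lambda$, up to an error $C\lambda\rho(\zeta)^2e^{\lambda\rho(\zeta)/2}$. Substitute $w=(\lambda^{-4}s,\lambda^{-2}\eta)$. Then $D\to-y\,\partial_y\rho(s,\eta)$ for $s\ne0$, and dominated convergence gives \eqref{l1}.

For \eqref{l2}, let $s$ be the time component of $w$. If $|s|\ge2|t|+1$, the spatial integral of $|\kappa(w-\zeta)-\kappa(w)|$ is at most $C\rho(\zeta)/|s|$. The remaining times contribute at most $C(1+\rho(\zeta))$. Hence
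$$\int|\kappa(w-\zeta)-\kappa(w)|\,e_\lambda(w)\,dw\le C(1+\rho(\zeta))\log(1/\lambda).$$
We may therefore replace $e^{\lambda D/2}$ by $1$ in \eqref{l2}. What remains is $\int\kappa(w)(e_\lambda(w+\zeta)-e_\lambda(w))dw$. The last difference is at most $\lambda^2\rho(\zeta)e^{\lambda\rho(\zeta)/2}e_\lambda(w)$ in absolute value, and the same substitution gives \eqref{l2}. These estimates also give the claimed bounds, so we can use dominated convergence in $\zeta$.

The edge between $1$ and $2$ carries the factor $K(\zeta)$ or $-(1+\lambda)\check K(\zeta)$, according to its direction. For each direction there are three trees. In two of them $3$ is a child, and their second factors add up to
$$\big(\check K(w-\zeta)-\check K(w)\big)-\lambda\check K(w).$$
By \eqref{l1} and \eqref{l2}, the contribution of these two trees tends to zero. In the third tree $3$ is the root, and the second factor is $\lambda K(w-\zeta)$ or $\lambda K(w)$. In either case its integral against $e^{\lambda D/2}e_\lambda$ tends to $-yj_K/2$. Altogether,
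$$\lim_{\lambda\to0}c_\lambda=-\frac{j_K}2\int(K-\check K)\,y\,e^{-\rho/2}=-\Big(\int K\,\partial_y\rho\,e^{-\rho/2}\Big)\Big(\int K\,y\,e^{-\rho/2}\Big).$$
For $t>0$, $K(t,y)$ has the sign of $-y$. So both integrals on the right are strictly negative. \fin

\head{Theorem 3.2} Fix $\lambda\in(0,1/2)$ with $c_\lambda\ne0$, and let
\begin{gather*}
g_N(z)=2N^{2/3}\big[\cos(Nz)+\cos((1+\lambda)Nz)+\cos((\lambda N+1)z)\big],\\
\bar g(z)=-2c_\lambda\cos z.
\end{gather*}
Then $g_N$ is bounded in $\cC^{-2/3}$ and tends to $0$ in $\cC^\gamma$ for every $\gamma<-2/3$. Let $X^N$ and $\bar X$ be the mild solutions of \eqref{eq} with fluxes $g_N$ and $\bar g$, and with $x$ as in Hypothesis 2.1 (ii). Then for every $p$
$$\lim_{N\to\infty}\sup_{t\le T}\|X^N_t-\bar X_t\|_p=0.$$
In particular, $X^N$ does not converge in law to the solution with flux $0$.

\pf \emph{Step 1: uniform estimates.} For $\gamma<0$ we have $\|g_N\|_{\cC^\gamma}\le CN^{\gamma+2/3}$. This proves the first assertion and shows that
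\begin{equation}\label{omN}
\omega_{g_N}(h)\le C\min\big(N^4h,(N^4h)^{-1}\big)^{1/48},\qquad\Lambda_{g_N}\le C.
\end{equation}
By Proposition 2.6, $Q_p(X^N)\le C$. Put $\Xi_{s,t}=\int_s^tS_{t-r}(g_N-\bar g)(X^N_r)dr$. By \eqref{size}, $\|\Xi_{s,t}\|_p\le C(t-s)^{5/6}$. It suffices to prove that
\begin{equation}\label{goal}
\varepsilon_N:=\sup_{s\le t}\|E_s\Xi_{s,t}\|_p\to0.
\end{equation}
Indeed, $\|E_s\Xi_{s,t}\|_p\le C\varepsilon_N^{1/5}(t-s)^{2/3}$, so \eqref{goal} and Lemma 2.2 give $\sup_t\|\partial\Xi_{0,t}\|_p\to0$. Since
$$X^N_t-\bar X_t=\partial\Xi_{0,t}+\int_0^t\partial S_{t-r}\big(\bar g(X^N_r)-\bar g(\bar X_r)\big)dr,$$
the convergence then follows from the singular Gronwall lemma.

\emph{Step 2: reduction to intervals of length of order $N^{-4}$.} Fix $L\ge1$. In \eqref{goal} we may assume $t-s\ge LN^{-4}$. Choose $n$ such that $h=2^{-n}(t-s)$ satisfies $L\le N^4h<2L$. Let $R$ be the remainder of Proposition 2.5 for $X^N$ and $\phi=g=g_N$. By Lemma 2.3 and \eqref{omN}, the terms $a_{t-s}(X^N_s)$ and $b_{t-s}(X^N_s)$ have norm at most $CN^{-1/12}$. So \eqref{partial} and \eqref{omN} give
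\begin{equation}\label{red}
\|E_s\Xi_{s,t}\|_p\le CN^{-1/12}+CL^{-1/48}+\sum_{[s',t']\in\cD_n}\|E_s\bar R_{s',t'}\|_p,
\end{equation}
where $\bar R_{s',t'}=R_{s',t'}-\int_{s'}^{t'}S_{t'-r}\bar g(X^N_r)dr$. Put $\ell=N^{-7/2}$. By \eqref{rem}, the intervals with $s'<s+\ell$ contribute at most $C(\ell+h)$. For the others it is enough to estimate $\|E_{s'-\ell}\bar R_{s',t'}\|_p$. In the next two steps $L$ is fixed, $N\to\infty$, and all estimates are uniform in $s'$ and in $r\in[s',t']$.

\emph{Step 3: Taylor expansion.} On $[s',t']$ write $X^N=Z+\psi$ with $Z_r=Z_{s',r}X^N_{s'}$, and let $\mathcal KF(r)=\int_{s'}^r\partial S_{r-r'}F_{r'}dr'$. Then $\psi=\mathcal Kg_N(Z+\psi)$. Put $\psi_1=\mathcal Kg_N(Z)$ and $\psi_2=\mathcal K[g_N'(Z)\psi_1]$. In the supremum norm, $\mathcal K$ has norm $O(N^{-2})$ and $g_N^{(k)}=O(N^{k+2/3})$. Taylor's formula gives successively
\begin{gather*}
N\psi=O(N^{-1/3}),\qquad N(\psi-\psi_1)=O(N^{-2/3}),\qquad N(\psi-\psi_1-\psi_2)=O(N^{-1}),\\
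g_N(X^N)=g_N(Z)+g_N'(Z)\psi_1+\Theta+O(N^{-1/3}),
\end{gather*}
where $\Theta=g_N'(Z)\psi_2+\frac12g_N''(Z)\psi_1^2$. The first two terms on the right are those defining $a$ and $b$. Hence
\begin{equation}\label{third}
R_{s',t'}=E_{s'}\int_{s'}^{t'}S_{t'-r}\Theta_r\,dr+o(h).
\end{equation}
Let $(n_1,n_2,n_3)=(k_1N,k_2N,k_3N+1)$ and $\mathcal M=\{\pm n_1,\pm n_2,\pm n_3\}$, so that $g_N(z)=N^{2/3}\sum_{m\in\mathcal M}e^{imz}$. At the point $\zeta_1=(r,\xi)$,
\begin{multline}\label{Theta}
\Theta=-N^2\sum_{m\in\mathcal M^3}\iint K(\zeta_1-\zeta_2)\Big[m_1m_2K(\zeta_2-\zeta_3)+\frac{m_1^2}2K(\zeta_1-\zeta_3)\Big]\\
\times\exp\Big(i\sum_jm_jZ(\zeta_j)\Big)d\zeta_2\,d\zeta_3,
\end{multline}
with $\zeta_2,\zeta_3\in[s',r]\times\R$. Substitute $\zeta_j=\zeta_1+(N^{-4}\tau_j,N^{-2}y_j)$. This produces a factor $N^{-4}$. The new time variables lie in $[-2L,0]$, and the integrand is dominated by an integrable function which does not depend on $N$.

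\emph{Step 4: the Gaussian limit.} Put $Z'_r=Z_{s'-\ell,r}X^N_{s'-\ell}$. Then $N|Z-Z'|\le CN^{5/3}\ell^{1/2}\to0$, so we may replace $Z$ by $Z'$ in \eqref{Theta}. Given $\cF_{s'-\ell}$, the field $Z'$ is Gaussian. Fix the rescaled points and consider the increments $N(Z'(\zeta_i)-Z'(\zeta_j))$. By \eqref{heat} and the bound on $J_p(X^N_{s'-\ell})$, their conditional means have norm $O((N^4\ell)^{-1/4})$, which tends to zero. Their conditional variances tend to $\rho(\tau_i-\tau_j,y_i-y_j)$. Indeed, by the Fourier expansion of $W_A$ they equal a Riemann sum for the integral defining $\rho$, up to an error $O((N^4\ell)^{-1/2})$. The conditional variance of $Z'(\zeta_1)$ itself is comparable to $\sqrt\ell$.

Since $\lambda<1/2$, for large $N$ there are only two kinds of triples $m$. Either $|m_1+m_2+m_3|\ge cN$, or $m$ is a permutation of $\pm(n_1,n_2,n_3)$. In the first case the conditional variance of $\sum m_jZ'(\zeta_j)$ tends to infinity, because $N^2\sqrt\ell\to\infty$. So the conditional expectation of the exponential tends to zero. In the second case
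$$\sum_jm_jZ'(\zeta_j)=\pm Z'(\zeta_1)+\sum_jm_j\big(Z'(\zeta_j)-Z'(\zeta_1)\big).$$
The conditional variance of the last sum tends to $2\mathcal V$, evaluated at the rescaled points labelled according to the permutation. Also $Z'_r-X^N_r\to0$ uniformly. Hence the conditional expectation of the exponential is $e^{-\mathcal V}E_{s'-\ell}\,e^{\pm iX^N_r}+o(1)$ in $\|\cdot\|_p$.

Summed over the six permutations, the kernel in \eqref{Theta} contains each of the six chains once. It contains each of the three other trees twice, with the factor $1/2$. By dominated convergence,
$$\big\|E_{s'-\ell}\big[\Theta_r+2c\big(N^4(r-s')\big)\cos X^N_r\big]\big\|_p\to0.$$
Here $c(u)$ is the integral defining $c_\lambda$, restricted to triples of points whose times differ by at most $u$. With \eqref{third} we obtain
$$\|E_{s'-\ell}\bar R_{s',t'}\|_p\le\frac{2h}L\int_0^{2L}|c(u)-c_\lambda|\,du+o(h).$$
We insert this in \eqref{red} and let first $N\to\infty$ and then $L\to\infty$. Since $c(u)\to c_\lambda$ by Lemma 3.1, \eqref{goal} follows.

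Finally, suppose that $\bar X$ had the law of $Z_{0,\cdot}x$. Comparing the semimartingale decompositions of the Fourier coefficients would give $\partial\cos(Z_{0,t}x)=0$ for almost all $t$. This is false, since $Z_{0,t}x$ is continuous and almost surely not constant. \fin

\section{Application}

We return to \eqref{full}. Let $f,g:\R\to\R$ be locally bounded Borel functions such that, for some constant $L$:

\smallskip\noindent(f) $f(z)\,{\rm sgn}\,z\le L(1+|z|)$ for all $z$;

\smallskip\noindent(g) $|g(z_1)-g(z_2)|\le L(1+|z_1|)$ whenever $|z_1-z_2|\le1$.

\smallskip\noindent
Neither condition involves continuity. For example, they hold for $f(z)=-z^{2m+1}+f_1(z)$ and $g(z)=z^2/2+g_1(z)$, where $f_1,g_1$ are arbitrary Borel functions of at most linear growth.

A \emph{mild solution} is an adapted process with paths in $C([0,T]\times\T)$ such that
$$X_t=Z_{0,t}x+\int_0^tS_{t-r}f(X_r)dr+\int_0^t\partial S_{t-r}g(X_r)dr,\qquad t\in[0,T].$$
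No further regularity or integrability is imposed.

\head{Proposition 4.1} Let $f,g$ be bounded Borel functions, and let $x$ be a bounded $\cF_0$-measurable random variable in $C(\T)$. Then \eqref{full} has a pathwise unique mild solution, and it is strong.

\pf For all the processes below, $X-Z_{0,\cdot}x$ lies in a fixed compact subset of $C([0,T]\times\T)$. So pointwise or $L^1$ convergence implies uniform convergence.

\emph{Step 1: $f=0$.} Let $X^{(n)}$ be the solution with flux $g_n=\Gamma_{1/n}g$. On $[s,T]$ with $s>0$, $Q_p(X^{(n)})$ is bounded uniformly in $n$, and $Q_p(X)<\infty$ for every mild solution $X$. Since $\Lambda_\phi\le C\|\phi\|_{\cC^{-1/2}}\le C\|\phi\|_{L^2(\R)}$, integrating $\Psi^\phi_{s,T}$ over $\T$ and using \eqref{size} gives
\begin{equation}\label{krylov}
E\int_s^T\!\int_\T\phi(X_r(\xi))\,d\xi\,dr\le C_s\|\phi\|_{L^2(\R)}
\end{equation}
for each of these processes. This holds for $\phi\in C_c^\infty(\R)$, and hence for all Borel $\phi\ge0$.

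By Theorem 2.7 for the initial values $S_\tau x$ and by \eqref{kato}, $X^{(n)}$ converges in probability to a process $X^0$, which again satisfies \eqref{krylov}. We have
$$|g_n(X^{(n)})-g(X^0)|\le|g_n-g_j|(X^{(n)})+|g_j(X^{(n)})-g_j(X^0)|+|g_j-g|(X^0).$$
As $g_n\to g$ boundedly and almost everywhere, \eqref{krylov} shows that $g_n(X^{(n)})\to g(X^0)$ in measure. So $X^0$ is a strong mild solution.

Let $X$ be any mild solution. By \eqref{krylov}, $g_n(X)\to g(X)$ in measure, so $X$ is a solution on $[s,T]$ in the sense of Definition 2.4. By Theorem 2.7 it is the limit of the solutions with flux $g_n$ started from $X_s$ at time $s$. By \eqref{kato}, their $L^1$ distance from $X^{(n)}$ is at most $|X_s-X^{(n)}_s|_1\le C\sqrt s$. Letting $s\to0$ gives $X=X^0$.

\emph{Step 2: weak solutions.} A mild solution for $(f,g)$ is a mild solution for $(0,g)$ driven by $W+\int f(X)dr$. By Girsanov's theorem and Step 1, a probabilistically weak solution exists. Moreover, the law of $(X,W)$ is always that of $(X^0,W-\int f(X^0)dr)$ under the density
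$$\exp\Big(\int_0^T\langle f(X^0_r),dW_r\rangle-\frac12\int_0^T|f(X^0_r)|_2^2\,dr\Big).$$
By \eqref{krylov}, this law is weakly continuous in $f$ under bounded almost everywhere convergence.

\emph{Step 3: comparison.} Let $X,\hat X$ be solutions with the same $x,W,g$ and with bounded reaction parts $f\le\hat f$, where $f$ is Lipschitz. By Step 1 and Girsanov's theorem, $X$ is the limit in probability of the solutions with flux $g_n$ and forcing $f(X)$. The same holds for $\hat X$ with forcing $\hat f(\hat X)$. Passing to the limit in \eqref{kato} along a subsequence gives
$$|(X_t-\hat X_t)^+|_1\le\int_0^t\!\int_\T1_{\{X\ge\hat X\}}\big(f(X)-f(\hat X)\big)^+d\xi\,dr\le C\int_0^t|(X_r-\hat X_r)^+|_1\,dr.$$
Hence $X\le\hat X$. In particular, pathwise uniqueness holds for Lipschitz $f$, and the solution is then strong by the Yamada-Watanabe theorem [Ku07].

\emph{Step 4: Borel $f$.} Following [GP93], put $f_{n,k}=\min_{n\le j\le k}\Gamma_{1/j}f$. These functions are Lipschitz, decrease in $k$ and increase in $n$, and $\lim_n\lim_kf_{n,k}=f$ almost everywhere. By Step 3 the corresponding strong solutions have the same monotonicity. So their iterated limit exists and has the form $F(x,W)$ with $F$ measurable and adapted. By Step 2, applied to each of the two limits, $(F(x,W),W)$ has the law of $(X,W)$ for any mild solution $X$. Thus $F(x,W)$ is a mild solution, and every mild solution equals $F(x,W)$ almost surely. \fin

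\head{Theorem 4.2} Assume (f) and (g). For every $x\in C(\T)$, equation \eqref{full} has a pathwise unique mild solution on $[0,T]$, and it is strong.

\pf For $R>|x|_\infty$ let $X^R$ be the solution given by Proposition 4.1 for the coefficients $f((-R)\vee z\wedge R)$ and $g((-R)\vee z\wedge R)$. Let $\tau_R$ be the first time at which $|X^R_t|_\infty=R$, with $\tau_R=T$ if there is none. A process which solves \eqref{full} until its supremum norm reaches $R$ can be continued from that time on as a solution of the truncated equation, by Proposition 4.1. So it agrees with $X^R$ up to $\tau_R$. This proves uniqueness and shows that the $X^R$ are consistent. It remains to bound $X=X^R$ on $[0,\tau_R]$ independently of $R$.

We argue pathwise. Put $Z_t=Z_{0,t}x$, $k_0=\sup|Z|$ and $Y=X-Z$. On $[0,\tau_R]$ we have $Y\in L^2(0,\tau_R;H^1)$ and
$$\partial_tY=\partial^2Y+f(X)+\partial g(X),\qquad Y_0=0.$$
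For $k\ge k_0$ let $U_k=(Y-k)^+$, and write $U=U_{k_0}$. On $\{Y>k\}$ we have $0<X\le U+2k_0$. There (f) and (g) give $f(X)\le C(1+U)$ and $|g(X)-g(Y)|\le C(1+U)$. Here and below $C$ depends only on $L,T,k_0$. By the chain rule and periodicity, $\int g(Y)\partial U_k\,d\xi=0$. Testing the equation with $U_k$ therefore yields
\begin{equation}\label{energy}
\frac d{dt}|U_k|_2^2+|\partial U_k|_2^2\le C\int_\T1_{\{Y>k\}}(1+U)^2d\xi.
\end{equation}
We use the inequality $|u|_6^6\le C|u|_2^4(|u|_2^2+|\partial u|_2^2)$. Gronwall's lemma for $k=k_0$ first gives $\iint U^6\le C$. Let $m(k)$ be the measure of $\{Y>k\}$ in $[0,\tau_R]\times\T$. By H\"older's inequality, the time integral of the right side of \eqref{energy} is at most $Cm(k)^{2/3}$. Hence
$$(k'-k)^6m(k')\le\iint U_k^6\le Cm(k)^2,\qquad k'>k\ge k_0.$$
Take $l_j=k_0+d(1-2^{-j})$. If $d$ is large enough, depending only on $C$ and $T$, induction gives $m(l_j)\le2^{-6j}T$. So $Y\le k_0+d$. The same argument applies to $-Y$. Thus, almost surely, $\tau_R=T$ for all large $R$. \fin

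The Kolmogorov operator of \eqref{full} is
$$L_0u(y)=\tfrac12{\rm Tr}\,D^2u(y)+\langle y,\partial^2Du(y)\rangle+\langle f(y),Du(y)\rangle-\langle g(y),\partial Du(y)\rangle.$$
We take for $D(L_0)$ the $C_b^2$ functions of finitely many Fourier coefficients of $y\in H$.

\head{Corollary 4.3} Let $f,g$ be bounded Borel functions and $x\in C(\T)$. The laws of $X_t$ form the only measurable family of probability measures $\mu_t$ on $H$ such that $\int_0^T\!\int_H|y|_2\,\mu_t(dy)dt<\infty$ and
$$\int_Hu\,d\mu_t=u(x)+\int_0^t\!\int_HL_0u\,d\mu_r\,dr,\qquad u\in D(L_0),\ t\in[0,T].$$

\pf The laws of $X_t$ solve this equation by It\^o's formula. For uniqueness we use the superposition principle on $\R^\infty$ [T14, Section 7.1]. It states that a weakly continuous probability solution of a Fokker-Planck equation on $\R^\infty$, each of whose coefficients is integrable for $\mu_t(dy)dt$, consists of the marginals of a solution of the martingale problem on $C([0,T];\R^\infty)$. We apply it after embedding $H$ in $\R^\infty$ by the real Fourier coefficients. By L\'evy's theorem, the martingale parts of the coordinates are independent Brownian motions. Variation of constants in each coordinate, and the boundedness of $f$ and $g$, show that the process is a mild solution of \eqref{full}. Its law is determined by Proposition 4.1. \fin

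\end{document}
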